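# Sharp convergence rates for Darcy's law in random porous media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Darcy's law with the sharp error $\sqrt\varepsilon$ for Stokes flow through random media of fixed porosity, in every bounded Lipschitz domain and every dimension $d\ge2$. The media have finite range of dependence, but no uniform geometric bound is assumed. They include Bernoulli and Poisson–Boolean pore spaces in their whole supercritical phases. The pressure, and the velocity in a weak norm, converge at every rate $\varepsilon^\gamma$ with $\gamma<1$. We also treat media with several microstructures.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain and let $\mathcal F\subset\mathbb R^d$ be an open set, the pore space. In $\Omega_\varepsilon=\Omega\cap\varepsilon\mathcal F$ consider the weak solution of
$$-\varepsilon^2\Delta u_\varepsilon+\nabla p_\varepsilon=f,\qquad \operatorname{div}u_\varepsilon=0,\qquad u_\varepsilon\in H^1_0(\Omega_\varepsilon).\tag{1.1}$$
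Velocities are always extended by zero. Darcy's law asserts that $u_\varepsilon\rightharpoonup K\xi$ and $p_\varepsilon\to P$, where $K$ is the permeability and
$$\xi=f-\nabla P,\qquad \operatorname{div}(K\xi)=0\ \text{ in }\Omega,\qquad K\xi\cdot n=0\ \text{ on }\partial\Omega .\tag{1.2}$$

### 1.1 Previous results

**Periodic media.** Convergence is due to Tartar [25] and Allaire [2]. Marušić-Paloka and Mikelić [20] obtained the rate $\varepsilon^{1/6}$. The sharp rate $\sqrt\varepsilon$ was proved by Jankowiak and Lozinski [16] for $d=2$, by Shen [22] for all $d$, and by Balazi, Allaire and Omnes [4] for connected solids. Shen [23] extended it to several microstructures separated by smooth interfaces.

Lozinski [19] recently obtained $\sqrt\varepsilon$ for Lipschitz geometries. He assumes that $\xi\in H^1(\Omega)$ and that the fluid cells along $\partial\Omega$ are uniformly John domains. In the presence of a boundary, all these works bound the pressure error by $\sqrt\varepsilon$ at best.

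**Random media.** Beliaev and Kozlov [7] proved Darcy's law without a rate for a class of stationary ergodic media; see also [5]. Belyaev and Efendiev [6] replaced the no-slip condition by a potential in order to avoid questions of percolation. Giunti [13] treated Poisson obstacles whose volume fraction tends to zero, and noted that her proof gives some algebraic rate in that regime.

To my knowledge, no convergence rate was known for a random medium of fixed porosity.

### 1.2 The media

Distances and diameters are measured in the sup norm. Write $Q_x(t)=x+(-t,t)^d$, $Q_x=Q_x(1)$ and $Q(t)=Q_0(t)$.

Let $\mathcal F=\mathcal F(\omega)$ be a random open set determined by i.i.d. variables $\omega=(\omega_z)_{z\in\mathbb Z^d}$. Let $\mathcal F_L$ be the union of its components of diameter larger than $L$, and $\mathcal F_\infty$ the union of the unbounded components. We assume the following.

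- **(H1)** Shifting $\omega$ by $z\in\mathbb Z^d$ shifts $\mathcal F$ by $z$, and $\mathcal F\cap[0,1]^d$ depends on a fixed finite set of the $\omega_z$.
- **(H2)** Almost surely $\mathcal F$ is a locally finite union of bounded Lipschitz domains, and $\mathbb E\,|[0,1]^d\setminus\mathcal F|>0$.
- **(H3)** With probability tending to $1$ as $L\to\infty$, the set $\mathcal F_L$ meets $Q(L)$, and $\mathcal F_L\cap Q(2L)$ lies in one component of $\mathcal F\cap Q(4L)$.

Conditions (H2) and (H3) are qualitative. They allow closed pores, arbitrarily large cavities and arbitrarily narrow throats, with no moment condition on the throats. In Section 6 we verify (H1)–(H3) for four models.

- **(E1)** The interior of the union of the closed unit cubes at the open sites of Bernoulli site percolation, for every $p\in(p_c,1)$.
- **(E2)** The union of open unit balls centred at a Poisson process, for every intensity $\lambda$ above the percolation threshold $\lambda_c$.
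- **(E3)** The complement of the corresponding closed balls, for $0<\lambda<\lambda_c$. For $d=2$ this is the whole range in which the fluid percolates [1].
- **(E4)** Any connected periodic Lipschitz set other than $\mathbb R^d$.

### 1.3 Results

A family of random variables is *tame* if each of its moments is bounded uniformly over the family. We write $A\preceq B$ if $A\le YB$ with $Y$ tame. The bounds may depend on the medium, the domain and the fixed exponents. They never depend on positions, scales, $\varepsilon$ or the data.

A random field is *stationary* if it shifts with $\omega$ as in (H1). Its mean is $\mathbb M[g]=\mathbb E\int_{[0,1]^d}g$. Let $\mathcal V$ be the space of stationary divergence-free fields $\phi$ that belong locally to $H^1_0(\mathcal F)$ and satisfy $\mathbb M[|\phi|^2+|\nabla\phi|^2]<\infty$.

**Theorem 1 (cell problem).** *Assume (H1)–(H3). For each $j$ there is a unique $W_j\in\mathcal V$ such that*
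$$\mathbb M[\nabla W_j:\nabla\phi]=\mathbb M[e_j\cdot\phi]\qquad\text{for all }\phi\in\mathcal V .\tag{1.3}$$
*The matrix $K=\mathbb M[W]$, where $W=(W_1,\dots,W_d)$, is symmetric and positive definite. Moreover $\|W\|_{H^1(Q(1))}\preceq1$. For every $\nu>0$ and every deterministic $g$ supported in $Q(R)$, $R\ge1$,*
$$\Big|\int g\cdot(W_j-\mathbb EW_j)\Big|\preceq R^\nu\|g\|_{L^2}.$$

Up to the factor $R^\nu$, this is the scaling of the central limit theorem.

Fix $\varphi\in C_c^\infty(Q(1))$ with $\int\varphi=1$, and put $\varphi_t=t^{-d}\varphi(\cdot/t)$ and $\xi_\varepsilon=\varphi_\varepsilon*(\xi1_\Omega)$.

**Theorem 2 (convergence rates).** *Assume (H1)–(H3). Let $\Omega$ be any bounded Lipschitz domain, $\|f\|_{H^1(\Omega)}\le1$ and $0<\varepsilon\le\frac12$.*

*(a) For $1\le a<2$,*
$$\|\varepsilon\nabla u_\varepsilon-(\nabla W)(\tfrac\cdot\varepsilon)\xi_\varepsilon\|_{L^2(\Omega)}+\|u_\varepsilon-W(\tfrac\cdot\varepsilon)\xi_\varepsilon\|_{L^a(\Omega)}\preceq\sqrt\varepsilon .\tag{1.4}$$
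*For $a=2$ the second term is $\preceq\sqrt\varepsilon\,|\log\varepsilon|^{1/d}$. The logarithm is absent if all cubes of some fixed size contain a fixed volume of solid.*

*(b) Fix $\vartheta>0$. There is a random set $G_\varepsilon$, contained in one component of $\Omega_\varepsilon$, with $\mathbb E|(\Omega\cap\varepsilon\mathcal F_\infty)\setminus G_\varepsilon|\le\vartheta+C\varepsilon$, such that for every $\gamma<1$*
$$\|u_\varepsilon-K\xi\|_{H^1(\Omega)^*}+\inf_{c\in\mathbb R}\|p_\varepsilon-P-c\|_{L^2(G_\varepsilon)}\preceq\varepsilon^\gamma .\tag{1.5}$$

The rate in (1.4) is sharp (Proposition 6.1). Some restriction of the pressure is unavoidable in (1.5), since its additive constant is undetermined in each closed pore. Theorem 3 in Section 5 extends Theorem 2 to several microstructures.

Theorem 2 is also new for periodic media. Part (a) needs neither $\xi\in H^1$ nor any condition on how $\partial\Omega$ cuts the cells. Part (b) raises the exponent for the pressure from $\frac12$ to any $\gamma<1$; here $G_\varepsilon$ contains all of $\Omega_\varepsilon$ outside a boundary layer of width $C\varepsilon$.

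I do not prove the endpoints $\nu=0$ and $\gamma=1$. Nor do I verify (H3) for overlapping solid balls when both phases percolate.

### 1.4 Method

The main obstacle is that the divergence equation has no usable bound in the degenerate parts of the medium. We enclose those parts in finite *islands*, and multiply velocity fields only by functions that are constant on each island. Such products create no divergence there, so the pressure inside an island never enters.

The probabilistic scheme, concentration combined with sensitivity estimates, comes from Gloria and Otto [15] and Gloria, Neukamm and Otto [14]. Closing the estimates by hole-filling follows Josien and Otto [18] and Duerinckx and Gloria [11]. Coarse-graining on good boxes was used for harmonic functions on percolation clusters by Armstrong and Dario [3] and Dario [10]. Lozinski [19] uses multilinear interpolation and differences of cell averages of the pressure in the periodic case. The duality behind (1.5) is in the spirit of Suslina [24].

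**Notation.** We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and product, and
$$\|g\|_A=\|g\|_{L^2(A)},\qquad\|g\|_z=\|g\|_{Q_z},\qquad\|g,H\|=\|g\|+\|H\|,\qquad\langle x\rangle=1+|x|.$$
Sites $y,z\in\mathbb Z^d$ are adjacent, $y\sim z$, if $|y-z|\le1$. Connectedness in $\mathbb Z^d$ refers to this relation. The constant $C$, the exponent $m=m(d)$ and the tame field $Y\ge1$ may change from line to line.

Products, powers and deterministic averages of tame variables are tame. If $Y(z)$ is tame, the Hölder and Markov inequalities show that
$$\sum_yY(y)\,1_{\{|y-z|\le Y(y)+Y(z)\}}\quad\text{and}\quad\sup_y\langle y\rangle^{-\nu}Y(y)\quad(\nu>0)\quad\text{are tame.}\tag{1.6}$$

## 2. Geometry of the medium

### 2.1 Good sites

Given an integer $L$ and $M\ge1$, put $F=L^{-1}\mathcal F_L$. A site $z$ is *good* if the following hold, and *bad* otherwise.

- **(G1)** $|Q_z\cap F|\ge1/M$ and $|Q_z\setminus F|\ge1/M$.
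- **(G2)** Every $h\in L^2(F\cap Q_z(2))$ with $\int h=0$, extended by zero, equals $\operatorname{div}b$ for some $b\in H^1_0(F\cap Q_z(5))$ with $\|\nabla b\|\le M\|h\|$.

Both conditions can be expressed through countably many test functions, so they are measurable.

**Lemma 2.1.** $\lim_{L\to\infty}\lim_{M\to\infty}\mathbb P(0\text{ is good})=1$.

*Proof.* Condition (G1) follows from (H2), (H3) and the law of large numbers.

A bounded Lipschitz domain is a finite union of Lipschitz domains of small diameter. So by (H2), $F\cap Q(2)$ is covered by finitely many Lipschitz domains contained in $F\cap Q(3)$. On the event in (H3), we can add finitely many balls in $F\cap Q(4)$ to make their union connected. On a connected finite union of bounded Lipschitz domains, the divergence has a bounded right inverse from mean-zero $L^2$ to $H^1_0$ [8]. Thus (G2) holds for some finite $M$. ∎

Fix $L$, larger than the range in (H1), and $M$ so that $\mathbb P(0\text{ is bad})$ is small. Replace $(\mathcal F,\varepsilon)$ by $(L^{-1}\mathcal F,L\varepsilon)$, and group the variables $\omega_z$ into blocks of side $L$. This multiplies velocities and $K$ by $L^{-2}$ and shrinks the support of $\varphi$. We may therefore assume $L=1$.

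Now $F$ is $\mathcal F$ without its components of diameter at most $1$, which we call *small pores*. The set $F\cap Q_z(5)$ depends only on the $\omega_y$ with $|y-z|\le9$. Sites congruent modulo $19$ are therefore good independently. If $\mathbb P(0\text{ is bad})$ is small enough, it follows that
$$\mathbb P(\text{all sites of }A\text{ are bad})\le e^{-2d|A|}\qquad\text{for every finite }A\subset\mathbb Z^d.\tag{2.1}$$
Counting self-avoiding paths gives
$$\mathbb P(z\text{ lies in a bad cluster of diameter}\ge t)\le e^{-t/2}.\tag{2.2}$$
The rest of this section uses only (2.1).

### 2.2 Islands

For a bad cluster $A$, let $\hat A$ be the union of $A$ and the finite components of $\mathbb Z^d\setminus A$. It is connected and lies in the smallest box containing $A$. Every edge leaving $\hat A$ starts in $A$.

If one cluster lies in a finite component of the complement of another, the two filled sets are nested. Otherwise they are disjoint and not adjacent. By (2.2), each site almost surely lies in finitely many filled sets. Call the maximal ones *islands*, and let $\mathcal C$ be the set of sites in no island. All sites of $\mathcal C$ are good.

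The set $\partial\hat A\subset\mathcal C$ of outer neighbours of an island is connected. We recall Timár's argument [26]. Suppose it splits into nonempty, non-adjacent parts $B_1,B_2$. Every triangle contains an even number of edges between $\hat A$ and $B_1$. Triangles generate all cycles modulo $2$, so the same holds for every cycle. But $\hat A$ and its complement are connected, so some cycle leaves $\hat A$ once, through $B_1$, and returns through $B_2$. This is a contradiction.

Define $T:\mathbb Z^d\to\mathcal C$ by $T(z)=z$ on $\mathcal C$. On an island $\hat A$, let $T$ be the lexicographically first site of $\partial\hat A$.

For a constant $\kappa\in(0,10^{-3}]$, to be fixed in Section 5 in terms of $\Omega$, put
$$r(x)=\max\Big\{100,\ \sup_A\big(100\operatorname{diam}A-\kappa\operatorname{dist}(x,A)\big)\Big\},$$
where $A$ runs over the bad clusters. The function $r$ is $\kappa$-Lipschitz, and it is tame by (2.2). Every filled set within distance $20$ of $x$ has diameter at most $r(x)/90$.

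Let $\chi_z$ be the multilinear hat function supported in $\overline{Q_z}$, and let $I[a]=\sum_za(z)\chi_z$. We have two properties.

- **(T1)** If $y\sim z$, then $T(y)$ and $T(z)$ are joined by a path in $\mathcal C$ whose sites $x$ satisfy $Q_x(5)\subset Q_z(r(z))$.
- **(T2)** For any $a$, the gradient of $I[a\circ T]$ vanishes a.e. outside $\bigcup_{z\in\mathcal C}Q_z$.

Property (T1) follows from the connectedness of $\partial\hat A$. For (T2), a unit cell with no vertex in $\mathcal C$ has all its vertices in one island.

Suppose $v\in H^1_{\rm loc}$ vanishes outside $F$. By (G1) and Poincaré's inequality,
$$\|v\|_z\le C\|\nabla v\|_z\quad(z\text{ good}),\qquad\|v\|_{Q_z(t)}\le Ct^d\|\nabla v\|_{Q_z(t)}\quad(t\ge r(z)).\tag{2.3}$$
Since $r$ is $\kappa$-Lipschitz, $\sum_zr(z)^{-d}1_{Q_z(r(z))}\le C$. Summing (2.3) therefore gives
$$\|r^{-m}v\|\le C\|\nabla v\|.\tag{2.4}$$

### 2.3 The pressure on good sites

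For a set $\Gamma$ of good sites, put $G(\Gamma)=F\cap\bigcup_{z\in\Gamma}Q_z$, and let $G=G(\mathcal C)$. For good $z$, let $\mu_z=1_{F\cap Q_z}/|F\cap Q_z|$ and $q_z=\int q\mu_z$.

**Lemma 2.2.** *Let $\Gamma$ be a finite connected set of good sites. Let $O\subset F$ be open and contain $F\cap Q_z(5)$ for all $z\in\Gamma$. Put*
$$\mathcal H=\{\phi\in H^1_0(O):\operatorname{div}\phi=0\text{ outside }G(\Gamma)\}.$$

*(a) Every mean-zero $h\in L^2(G(\Gamma))$ equals $\operatorname{div}b$ for some $b\in H^1_0(F\cap\bigcup_{z\in\Gamma} Q_z(5))$ with $\|b\|_{H^1}\le C|\Gamma|^2\|h\|$.*

*(b) A bounded functional on $H^1_0(O)$ that vanishes on divergence-free fields has the form $(q,\operatorname{div}\phi)$ on $\mathcal H$. Here $q\in L^2(G(\Gamma))$ is unique up to a constant.*

*(c) If $(q,\operatorname{div}\phi)=(g,\phi)+(H,\nabla\phi)$ on $\mathcal H$, then for $y\sim z$ in $\Gamma$*
$$\|q-q_z\|_{F\cap Q_z}+|q_y-q_z|\le C\|g,H\|_{Q_z(5)}.$$

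*Proof.* (a) Split $h=\sum h_z$ into disjointly supported pieces, with $h_z$ supported in $F\cap Q_z$. With $c_z=\int h_z$ and a fixed $z_0\in\Gamma$,
$$h=\sum_z(h_z-c_z\mu_z)+\sum_zc_z(\mu_z-\mu_{z_0}).$$
Telescope $\mu_z-\mu_{z_0}$ along a path in $\Gamma$ and apply (G2) to every term.

(b) By (a), the functional is a bounded linear function of $\operatorname{div}\phi$. Apply the Riesz theorem.

(c) Test with the fields given by (G2) for $(q-q_z)1_{F\cap Q_z}$ and for $\mu_y-\mu_z$. ∎

By (a), $G(\Gamma)$ lies in one component of $O$. Every mean-zero $h\in C_c^\infty(G(\Gamma))$ is then the divergence of a field in $C_c^\infty(O)$. Hence $q$ agrees with the usual de Rham pressure up to a constant.

## 3. The cell problem on a torus

Let $N$ be a large power of $6$. Extend $(\omega_z)_{z\in[-N/2,N/2)^d}$ periodically, and work on $\mathbb T=\mathbb R^d/N\mathbb Z^d$. All bounds in this section are uniform in $N$.

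Let $\mathcal E$ be the event that all bad clusters of the periodic configuration have diameter at most $\sqrt N$. Short paths do not see the periodicity, so $\mathbb P(\mathcal E^c)\le N^de^{-\sqrt N/2}$. On $\mathcal E$ the constructions of Section 2 are periodic and descend to $\mathbb T$. Off $\mathcal E$ we set $r=100$ and let all velocities and pressures be zero. Then $r$ is tame and $r\le100\sqrt N$.

Let $V$ be the space of divergence-free fields in $H^1_0(F)$ on $\mathbb T$. Given data $(g,H)$, put $\Lambda(\phi)=(g,\phi)+(H,\nabla\phi)$. By (2.4) there is a unique $v\in V$ with
$$(\nabla v,\nabla\phi)=\Lambda(\phi)\quad(\phi\in V),\qquad\text{and}\qquad\|\nabla v\|\le C\|r^mg,H\|.\tag{3.1}$$
Lemma 2.2 gives a pressure $q$ on $G$. Extend it by $\tilde q=I[z\mapsto q_{T(z)}]$. Summing Lemma 2.2(c) along the paths of (T1) gives
$$\|\nabla\tilde q\|_z+\|(q-\tilde q)1_G\|_z\le Cr(z)^m\|\nabla v,g,H\|_{Q_z(r(z))}.\tag{3.2}$$

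In this section, $(W,\pi)$ denotes the solution for $g=e_j$, $H=0$. The fields $W$ and $\nabla\tilde\pi$ are stationary under the shifts of the torus. Moreover $\|W,\nabla W,\nabla\tilde\pi\|\le N^C$.

### 3.1 Local surgery and hole-filling

For $20r(0)\le\rho\le N/36$ define
$$\eta=I[\eta_0\circ T],\qquad\eta_0(x)=\min\{1,(4-|x|/\rho)_+\}.\tag{3.3}$$
On $Q(7\rho)$ we have $r\le\rho/10$, and everywhere $|T(z)-z|\le r(z)$. Hence $\eta=1$ on $Q(2\rho+4)$, $\eta=0$ outside $Q(5\rho-4)$, and $|\nabla\eta|\le Cr/\rho$. Put
$$A'=Q(5\rho)\setminus\overline{Q(2\rho)},\qquad A=Q(6\rho)\setminus Q(\rho).$$

**Lemma 3.1.** *For $v\in V$ and a site $z$, there is $v^\flat\in V$ that vanishes on $Q_z(20)$, equals $v$ outside $Q_z(120r(z))$, and satisfies*
$$\|v-v^\flat\|_{H^1}\le Cr(z)^m\|\nabla v\|_{Q_z(120r(z))}.$$

*Proof.* Take $z=0$ and $\rho=20r(0)$. Let $\Gamma$ be the union of the paths of (T1) over all pairs of adjacent sites in $A'$. It is connected because $d\ge2$, and $Q_x(5)\subset A$ for $x\in\Gamma$.

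By (T2), the function $v\cdot\nabla\eta=\operatorname{div}(\eta v)$ vanishes outside $G(\Gamma)$. Write it as $\operatorname{div}b$ by Lemma 2.2(a), and put $v^\flat=(1-\eta)v+b$. The bound follows from (2.3). ∎

**Lemma 3.2.** *There are $\alpha\in(0,1)$ and a tame $r_*\ge1$ such that, for $1\le\rho\le R\le N$,*
$$\|\nabla W\|^2_{Q(\rho)}\le C(r_*\rho/R)^\alpha\big(\|\nabla W\|^2_{Q(R)}+R^d\big).\tag{3.4}$$
*If the data in (3.1) are supported in $Q(\rho)$, then*
$$\|\nabla v\|^2_{\mathbb T\setminus Q(R)}\le C(r_*\rho/R)^\alpha\|\nabla v\|^2.\tag{3.5}$$

*Proof.* For $20r(0)\le\rho\le N/36$, summing (3.2) gives
$$\|r^{-m}\nabla\tilde q\|_{A'}+\|r^{-m}(q-\tilde q)\|_{G\cap A'}\le C\|\nabla v,g,H\|_A.\tag{3.6}$$
Fix this $m$ and put $m'=4d(m+1)$.

*The scale $r_*$.* We claim that, for a suitable constant $C_*$, the bound
$$\int_{Q(6\rho)}r^{m'}\le C_*\rho^d\tag{3.7}$$
fails with probability decaying faster than every power of $\rho$.

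Let $r_t$ be defined like $r$, using only clusters of diameter at most $t=\log^2\rho$. By (2.2), $r=r_t$ on $Q(7\rho)$ except with probability $C\rho^de^{-ct}$. The variable $r_t(z)$ is tame, is at most $100t$, and depends only on sites within distance $Ct$ of $z$. Split $\sum_zr_t(z)^{m'}$ into $(Ct)^d$ sums of independent variables. Hoeffding's inequality then proves the claim.

Consequently there is a tame $r_*\ge20r(0)$ such that (3.7) holds for every power $\rho$ of $6$ in $[r_*,N/36]$.

*One scale.* Fix such a $\rho$, and let $c$ be the mean of $\tilde q$ on $A'$. Define $1/a_\pm=\frac12\pm\frac1{4d}$. By Hölder's inequality, (3.7) and the Sobolev–Poincaré inequality,
$$\|r(\tilde q-c)\|_{A'}\le C\rho^{1/4}\|\tilde q-c\|_{L^{a_-}(A')}\le C\rho^{3/4}\|\nabla\tilde q\|_{L^{a_+}(A')}\le C\rho\|r^{-m}\nabla\tilde q\|_{A'}.$$
Also, (3.7) implies $r^{m+1}\le C\rho$ on $A'$. With (3.6) we obtain
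$$\|r(q-c)\|_{G\cap A'}\le C\rho\|\nabla v,g,H\|_A.$$

By (T2), the divergence of $\eta v$ vanishes outside $G$. Testing with $\eta v$ gives
$$\int\eta|\nabla v|^2-\Lambda(\eta v)=(q-c,v\cdot\nabla\eta)-(\nabla v,v\otimes\nabla\eta).$$
On the right, $v$ appears only on cubes $Q_z\subset A'$ with $z$ good, where the first inequality of (2.3) applies. Thus
$$\Big|\int\eta|\nabla v|^2-\Lambda(\eta v)\Big|\le C\|\nabla v,g,H\|_A^2,\tag{3.8}$$
with a deterministic constant. Since $\|\nabla v\|^2=\Lambda(v)$, the same holds with $1-\eta$ in place of $\eta$.

*Iteration.* Let $E(\rho)=\|\nabla W\|^2_{Q(\rho)}$. By (2.3) and (3.7), $\int\eta|W|\le C\rho^{d/2}E(6\rho)^{1/2}$. So (3.8) gives
$$E(\rho)\le C\big(E(6\rho)-E(\rho)\big)+\tfrac12E(6\rho)+C\rho^d.$$
Hence $E(\rho)\le6^{-\alpha}E(6\rho)+C\rho^d$ for some $\alpha\in(0,1)$.

If the data are supported in $Q(\rho)$, then (3.8) for $1-\eta$ gives $\|\nabla v\|^2_{\mathbb T\setminus Q(6\rho)}\le C\|\nabla v\|_A^2$. After decreasing $\alpha$, this yields
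$$\|\nabla v\|^2_{\mathbb T\setminus Q(6\rho)}\le6^{-\alpha}\|\nabla v\|^2_{\mathbb T\setminus Q(\rho)}.$$

For general $\rho\le R$, iterate these inequalities over the powers of $6$ between $r_*\rho$ and $R/36$. If there are none, (3.4) and (3.5) are trivial. ∎

### 3.2 Sensitivity and moments

A superscript $z$ means that $\omega_z$ has been replaced by an independent copy. We use the following inequality [9, Theorem 2]. For a function $Z$ of finitely many independent variables and $k\ge2$,
$$\|(Z-\mathbb EZ)_+\|_{L^k(\mathbb P)}\le C_k\Big\|\Big(\sum_z(Z-Z^z)_+^2\Big)^{1/2}\Big\|_{L^k(\mathbb P)}.\tag{3.9}$$

For $R=1,6,\dots,N$ put
$$Z_R=R^{-d/2}\|\nabla W\|_{Q(R)},\qquad X=1+\max_RZ_R .$$
Let $X(z)$ be the same quantity centred at $z$. Then $\|\nabla W\|_{Q_z(t)}\le Ct^{d/2}X(z)$ for all $t\ge1$. For $0<\nu<\alpha/3$ put
$$X^*=\max_z\langle z\rangle^{-\nu}\big(X(z)+X^z(z)\big).$$
Both $X(z)$ and $X^z(z)$ have the law of $X$. Hence $\|X^*\|_{L^k(\mathbb P)}\le C\|X\|_{L^k(\mathbb P)}$ for $k>d/\nu$.

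**Lemma 3.3.** *Let $(g,H)$ be supported in $Q(R)$, where $g$, $H$ and $R\ge1$ may be random. Then*
$$\Big(\sum_z1_{\mathcal E\cap\mathcal E^z}|\Lambda(W-W^z)|^2\Big)^{1/2}\preceq R^{3\nu}X^*\|g,H\|.$$

*Proof.* Let $v$ solve (3.1) in the configuration $\omega$. Apply Lemma 3.1 at $z$ to $v$ in the configuration $\omega$, and to $W^z$ in the configuration $\omega^z$.

Since $F=F^z$ outside $Q_z(10)$, both $v^\flat$ and $W^{z\flat}$ belong to $V\cap V^z$. In particular $(\nabla v^\flat,\nabla(W-W^z))=0$. Testing (3.1) with $W-W^{z\flat}$ therefore gives
$$\Lambda(W-W^z)=\Lambda(W^{z\flat}-W^z)+(\nabla v,\nabla(W^z-W^{z\flat}))+(\nabla(v-v^\flat),\nabla(W-W^z)).$$
Every term on the right is local, so
$$|\Lambda(W-W^z)|\le Y(z)\langle z\rangle^\nu X^*\|\nabla v,g,H\|_{Q_z(Y(z))}.$$
Square and sum over $z$. By (1.6), and then by (3.5) on dyadic annuli, the sum is
$$\preceq(X^*)^2\int\langle x\rangle^{3\nu}\big(|\nabla v|^2+|g|^2+|H|^2\big)\preceq(X^*)^2R^{3\nu}\|\nabla v,g,H\|^2.$$
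Finally, $\|\nabla v\|\preceq R^\nu\|g,H\|$ by (3.1) and (1.6). ∎

Every variable to which we apply (3.9) is bounded by $N^C$. The events $(\mathcal E\cap\mathcal E^z)^c$ therefore contribute less than any negative power of $N$, and we ignore them.

**Proposition 3.4.** *We have $X\preceq1$. For $B\in\{W,\nabla\tilde\pi\}$, $\nu>0$, and deterministic $g$ supported in $Q(R)$ with $1\le R\le N/10$,*
$$|(g,B-\mathbb EB)|\preceq R^\nu\|g\|.\tag{3.10}$$

*Proof. Moments of $X$.* By (3.1), $Z_N\preceq1$. By stationarity, $\mathbb EZ_R\le\bar Z$ for a constant $\bar Z$.

Take $g=0$ and $H=R^{-d/2}1_{Q(R)}\nabla W/\|\nabla W\|_{Q(R)}$, with $H=0$ if the denominator vanishes. Then $Z_R-Z_R^z\le\Lambda(W-W^z)$. Let $\nu=\alpha/16$, $k>d/\nu$ and $2\le k'<k$. Lemma 3.3, (3.9) and Hölder's inequality give
$$\|(Z_R-\bar Z)_+\|_{L^{k'}(\mathbb P)}\le CR^{-d/2+3\nu}\|X\|_{L^k(\mathbb P)}.$$
Summing over scales, the variable $\Xi=1+\max_RR^{d/2-4\nu}(Z_R-\bar Z)_+$ satisfies
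$$\|\Xi\|_{L^{k'}(\mathbb P)}\le C\|X\|_{L^k(\mathbb P)}.$$

Let $R$ be the least scale with $R^{d/2-4\nu}\ge\Xi$, or $R=N$ if there is none. For scales $\rho\ge R$ we have $Z_\rho\le\bar Z+1+Z_N$. For $\rho<R$, (3.4) gives $Z_\rho^2\le Cr_*R^{d-\alpha}(1+Z_R^2)$. Therefore
$$X\preceq\Xi^\theta,\qquad\theta=\frac{d-\alpha}{d-\alpha/2}<1.$$
Choose $k'\in(\theta k,k)$. Then $\|X\|_{L^k(\mathbb P)}\le C\|X\|_{L^k(\mathbb P)}^\theta$. Since $X\le N^C$, these norms are finite, and $X\preceq1$ follows. Consequently $X^*\preceq1$ for every $\nu$.

*The velocity.* Apply (3.9) to $\pm(g,W)$ and use Lemma 3.3. Since $\nu$ is arbitrary, this gives (3.10).

*The pressure.* Since $\sum\chi_y=1$,
$$Z:=(g,\nabla\tilde\pi)=\sum_{y\sim y'}c_{yy'}(\pi_{T(y)}-\pi_{T(y')}),\qquad c_{yy'}=\int\chi_{y'}\nabla\chi_y\cdot g .$$
The coefficients are deterministic, and $|c_{yy'}|\le C\|g\|_y$.

By (T1) and Lemma 2.2(a), there is $b_{yy'}\in H^1_0(F\cap Q_y(r(y)))$ with divergence $\mu_{T(y)}-\mu_{T(y')}$ and norm at most $Cr(y)^m$. It satisfies
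$$\pi_{T(y)}-\pi_{T(y')}=(\nabla W,\nabla b_{yy'})-(e_j,b_{yy'}).\tag{3.11}$$
Put $H=\sum c_{yy'}\nabla b_{yy'}$. This field is supported in $Q(4R+r(0))$, and $\|H\|\preceq R^\nu\|g\|$.

Resampling $\omega_z$ changes only clusters that contain or neighbour a site of $Q_z(10)$. Suppose $|y-z|>4(r(z)+r^z(z))$. Then $T$ and $T^z$ agree at $y$ and $y'$, and $F=F^z$ on $Q_y(r(y))$. So (3.11) also holds in the configuration $\omega^z$, with the same $b_{yy'}$.

We bound the remaining pairs directly, using (3.11) in each configuration. This gives
$$|Z-Z^z|\le|(H,\nabla(W-W^z))|+Y(z)\|g\|_{Q_z(Y(z))}.$$
Now (3.10) follows from Lemma 3.3, (1.6), and (3.9) applied to $\pm Z$. ∎

## 4. Proof of Theorem 1

**The limit $N\to\infty$.** Mark the objects of Section 3 with a subscript $N$, and put $\pi_N'=(\pi_N-\tilde\pi_N)1_{G_N}$. All are functions of the same $\omega$. By Proposition 3.4, (2.3) and (3.2), a subsequence of $(W_N,\nabla W_N,\nabla\tilde\pi_N,\pi_N')$ converges weakly in $L^2(\mathbb P;L^2(Q))$ for every cube $Q$. Denote the limit by $(W_j,\nabla W_j,\nabla\tilde\pi_j,\pi_j')$.

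Testing against functions of finitely many $\omega_z$ shows that the limit is stationary. Since $\tilde\pi_N$ is periodic, $\mathbb M[\nabla\tilde\pi_j]=0$. By lower semicontinuity, (3.10) holds for all $R\ge1$, and
$$\|W_j,\nabla W_j,\nabla\tilde\pi_j,\pi_j'\|_z\preceq1.\tag{4.1}$$

We claim that $W_j\in\mathcal V$, that $W_j=0$ outside $F$, and that
$$(\nabla W_j,\nabla\phi)=(e_j,\phi)+(\tilde\pi_j+\pi_j',\operatorname{div}\phi)\tag{4.2}$$
for all compactly supported $\phi\in H^1_0(F)$ whose divergence vanishes outside $G$.

Fix a cube $Q$. With probability tending to one, $\mathcal E$ holds and $(F_N,G_N)$ agrees with $(F,G)$ in $Q$. Multiply the fields and the force $e_j$ by the indicator of this event. For each $\omega$, the claimed properties in $Q$ are then closed linear conditions that do not depend on $N$. By Mazur's lemma they hold almost surely in the limit.

**Potentials.** Put $Ke_j=\mathbb M[W_j]$. Fix $\beta\in(\frac12,1)$, and let $B$ be $W_j-Ke_j$ or $\nabla\tilde\pi_j$. With $\psi^i(x)=x_i\varphi(x)$ and $\psi_t^i=t^{-d}\psi^i(\cdot/t)$, we have $\partial_t\varphi_t=-\sum_i\partial_i\psi^i_t$. Therefore
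$$B-\varphi_R*B=\sum_i\partial_i\Theta^i_RB,\qquad\Theta_R^iB=\int_0^R\psi^i_t*B\,dt .$$

The function $\mathbb EB$ is periodic with mean zero. By Fourier series, its convolutions with $\varphi_t$ and $\psi_t$ are $O(t^{-d})$. Together with (3.10) and $d\ge2$, this gives
$$|\varphi_t*B|+|\psi_t*B|\preceq t^{-\beta}\qquad(t\ge1).$$
For $t\le1$ we use (4.1) and Young's inequality.

For $B=W_j-Ke_j$, define the skew matrix $(\sigma_{j,R})_{ik}=\Theta_R^kB_i-\Theta_R^iB_k$. Also put $\tau_{j,R}=\tilde\pi_j-\varphi_R*\tilde\pi_j=\sum_i\Theta_R^i\partial_i\tilde\pi_j$. Since $\operatorname{div}W_j=0$, we obtain for $R\ge1$
$$\|\sigma_{j,R},\tau_{j,R}\|_z\preceq R^{1-\beta},\qquad\|W_j-Ke_j-\operatorname{div}\sigma_{j,R}\|_z+\|\nabla\tilde\pi_j-\nabla\tau_{j,R}\|_z\preceq R^{-\beta}.\tag{4.3}$$
Normalise $\int_{Q(1)}\tilde\pi_j=0$. Taking $R=\langle z\rangle$ and integrating $\varphi_R*\nabla\tilde\pi_j$ along segments gives
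$$\|\tilde\pi_j\|_z\preceq\langle z\rangle^{1-\beta}.\tag{4.4}$$

**Identification.** Let $\phi\in\mathcal V$. Its integral over each small pore is zero, so in (1.3) we may assume that $\phi=0$ outside $F$. On the event $\{20r(0)\le\rho\}$, test (4.2) with $\eta\phi$, where $\eta$ is given by (3.3):
$$\int\eta\,(\nabla W_j:\nabla\phi-e_j\cdot\phi)=(\tilde\pi_j+\pi_j',\phi\cdot\nabla\eta)-(\nabla W_j,\phi\otimes\nabla\eta).$$
We have $|\eta-\eta_0|+|\nabla\eta|\le Cr/\rho$. By (4.1) and (4.4), the right side is $O(\rho^{d-\beta})$ in $L^1(\mathbb P)$. Take expectations, divide by $\rho^d$ and let $\rho\to\infty$. This proves (1.3).

The difference of two solutions is constant in space and vanishes on the solid, so the solution is unique. Uniqueness also shows that $W_j$ is stationary under the original lattice shifts, and not only under shifts of the blocks.

**Positivity.** By (1.3), $K_{ij}=\mathbb M[\nabla W_i:\nabla W_j]$. Suppose $e\cdot Ke=0$, and form $W_e,\tilde\pi_e,\pi_e'$ by linearity. Then $W_e=0$. By (4.2) and Lemma 2.2(a), $\tilde\pi_e+\pi_e'-e\cdot x$ is constant on $G$.

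Average this function against $\mu_{T(z)}$ and $\mu_{T(0)}$, and use (4.4). We get $|e\cdot z|\preceq\langle z\rangle^{1-\beta}$ for all $z$, so $e=0$. ∎

## 5. Error estimates

### 5.1 Several microstructures

Let $\Omega^1,\dots,\Omega^n$ be disjoint Lipschitz subdomains of $\Omega$ whose closures cover $\overline\Omega$. Let $\mathcal F^1,\dots,\mathcal F^n$ satisfy (H1)–(H3) on a common probability space. Choose $L$ and $M$ that work for all of them, and rescale to $L=1$. Put
$$D=\varepsilon^{-1}\Omega,\qquad D^\ell=\varepsilon^{-1}\Omega^\ell,\qquad\delta_\ell=\operatorname{dist}(\cdot,\mathbb R^d\setminus D^\ell),\qquad\delta=\sum_\ell\delta_\ell .$$

A *composite* is a random open set $\mathcal F$, possibly depending on $\varepsilon$, that agrees with $\mathcal F^\ell$ on $\{\delta_\ell>1\}$ and whose bad sites satisfy (2.1). The last condition excludes sealed interfaces. The medium of [23], continued outside $\Omega$ by one of its patterns, is a composite with no bad sites when $L,M$ are large and $\varepsilon$ is small.

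Let $K=\sum K^\ell1_{\Omega^\ell}$ and $\|f\|_*=\sum_\ell\|f\|_{H^1(\Omega^\ell)}$. Let $s\in(0,\frac12]$ be such that the solutions of (1.2) satisfy
$$\|\xi\|_{L^2(\{x\in\Omega:\ \operatorname{dist}(x,\bigcup\partial\Omega^\ell)<t\})}\le Ct^s\|f\|_*\qquad\text{for all }f\text{ and }t>0.\tag{5.1}$$
Such an $s$ always exists, by the Sobolev embedding and Meyers' estimate. If the interfaces and $\partial\Omega$ are disjoint $C^2$ hypersurfaces, piecewise $H^2$ regularity gives $s=\frac12$.

**Theorem 3.** *Let $\mathcal F$ be a composite and $\|f\|_*\le1$. Then Theorem 2(a) holds with $\varepsilon^s$ in place of $\sqrt\varepsilon$, and with*
$$\sum_\ell W^\ell(\tfrac\cdot\varepsilon)\,\varphi_\varepsilon*(\xi1_{\Omega^\ell})$$
*in place of $W(\frac\cdot\varepsilon)\xi_\varepsilon$, and likewise for $\nabla W$. Estimate (1.5) holds for every $\gamma<2s$, with $G_\varepsilon$ defined in Step 2 below.*

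*Theorem 3 implies Theorem 2.* Take $n=1$ and $\mathcal F=\mathcal F^1$. We check (5.1) with $s=\frac12$. Extend $f$ to a compactly supported $H^1$ field, and solve $\operatorname{div}K\nabla P_1=\operatorname{div}Kf$ with $P_1\in H^2_{\rm loc}(\mathbb R^d)$. The field $f-\nabla P_1$ satisfies (5.1) by the trace inequality.

The function $P-P_1$ solves the homogeneous equation with $L^2$ Neumann data. By the Jerison–Kenig estimate [17], the nontangential maximal function of its gradient is bounded in $L^2(\partial\Omega)$ by those data. This gives (5.1).

It remains to bound the volume. By (2.2),
$$\mathbb P(0\notin\mathcal C)\le\sum_y\min\{\mathbb P(0\text{ is bad}),\,e^{-|y|/2}\},$$
which Lemma 2.1 makes as small as we wish. Since $r$ is tame, the part discarded in Step 2 has expected volume $O(\varepsilon)$. ∎

### 5.2 Proof of Theorem 3

Put $u(x)=u_\varepsilon(\varepsilon x)$ and $p(x)=\varepsilon^{-1}p_\varepsilon(\varepsilon x)$. Rescale $f,\xi$ like $u$, and $P$ like $p$. Then $-\Delta u+\nabla p=f$ in $\mathcal F\cap D$. By homogeneity we may normalise
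$$\|f\|_*:=\|f\|_D+\varepsilon^{-1}\sum_\ell\|\nabla f\|_{D^\ell}\le1 .$$
Data are extended by zero outside $D$, and their gradients are taken within each $D^\ell$. The symbols $F,\mathcal C,T$ refer to the composite, and a superscript $\ell$ refers to $\mathcal F^\ell$. Let $r$ be the largest of the $n+1$ radius functions.

**Step 1. Majorants and small pores.** Call a field $\xi$ *admissible* if
$$\big\||\xi|+\delta|\nabla\xi|\big\|_{\{\delta<t\}}\le C(\varepsilon t)^s\qquad(t\ge1).$$
Every field with $\|\cdot\|_*\le C$ is admissible, by the trace inequality. So is the Darcy field $f-\nabla P$, by (5.1) and the interior $H^2$ estimate on Whitney cubes.

Fix $\beta\in(\frac12,1)$ with $\beta\ne2s$, and let $\gamma_0=\min\{\beta,2s\}$. For admissible $\xi$ put
$$\mathsf a(z)=\sum_y\langle y-z\rangle^{-d-2}\big\||\xi|+\delta|\nabla\xi|\big\|_y,\qquad\mathsf e(z)=\langle\delta(z)\rangle^{-\beta}\mathsf a(z).$$
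Between $y$ and $z$, both functions change by at most a factor $\langle y-z\rangle^{d+3}$.

Young's inequality and summation over dyadic layers give $\|\langle\delta\rangle^{-b}\mathsf a\|_{\ell^2}\le C\varepsilon^{\min\{b,s\}}$ for $b\in[0,1]\setminus\{s\}$. Hence, if $\mathsf a'$ is the majorant of a second admissible field,
$$\|\mathsf a\|_{\ell^2}\le C,\qquad\|\mathsf e\|_{\ell^2}\le C\varepsilon^s,\qquad\sum_z\mathsf e\,\mathsf a'\le C\varepsilon^{\gamma_0}.\tag{5.2}$$

The problem in the small pores decouples from the rest. Assign each small pore to a site $z$ such that $Q_z(2)$ contains it, and let $u^{(z)}$ be the part of $u$ in the pores assigned to $z$. For the Darcy field $\xi$ and a suitable constant vector $c$,
$$\|\nabla u^{(z)}\|^2=(f,u^{(z)})=(\xi-c,u^{(z)})\le C\mathsf e(z)\|\nabla u^{(z)}\|.$$
So the part of $u$ in the small pores has $H^1$ norm at most $C\varepsilon^s$. Its pairing with any $f'$ with $\|f'\|_*\le1$ is the Dirichlet product of two such parts, and is at most $C\varepsilon^{2s}$. We may therefore work in $O=F\cap D$.

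**Step 2. The pressure near the boundary.** Let $\delta_D=\operatorname{dist}(\cdot,\mathbb R^d\setminus D)$. Let $\mathbb Z_D$ be the connected set of sites $z$ such that $Q_z$ meets $D$. Since $\Omega$ is Lipschitz, there is $C_0\ge1$ with two properties.

- For $x\in\overline D$ and $t\le1/(C_0\varepsilon)$, some point within distance $C_0t$ of $x$ has $\delta_D\ge t$.
- Any $x,y\in D$ are joined by a curve of length at most $C_0|x-y|$ on which $\delta_D\ge\min\{\delta_D(x),\delta_D(y)\}/C_0$.

Put $C_1=8C_0$. We may assume $r\le1/(2C_0C_1\varepsilon)$ on $\mathbb Z_D$. Indeed, the complementary event has probability smaller than every power of $\varepsilon$. On it we set $G_\varepsilon=\emptyset$, and all the velocity errors are trivially $\preceq\varepsilon^{-C}$.

For $z\in\mathbb Z_D$, let $z'$ be a nearest site with $\delta_D(z')\ge C_1r(z)$. Then $|z'-z|\le Cr(z)$. If $y\sim z$, there is a lattice path from $y'$ to $z'$ inside $Q_z(C_2r(z))$ on which $\delta_D\ge3r(z)$. Here $C_2$ depends only on $C_0$.

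Fix $\kappa\le1/C_2$, so that $r\le2r(z)$ on this path. Applying (T1) to each step gives a path in $\mathcal C$ from $T(y')$ to $T(z')$. Its sites $x$ satisfy $Q_x(5)\subset D\cap Q_z(Cr(z))$.

Let $\Gamma$ be the union of these paths. It is connected and contains
$$\Gamma_0=\{z\in\mathcal C:\delta_D(z)\ge C_1r(z)\},$$
on which $T(z')=z$. Put $G_0=G(\Gamma_0)$ and $G_\varepsilon=\varepsilon G_0$. Let $\mathcal H$ be the space of Lemma 2.2 for $(O,\Gamma)$.

Suppose that
$$(q,\operatorname{div}\phi)=(g_1,\phi)+(H_1,\nabla\phi)\qquad(\phi\in\mathcal H).\tag{5.3}$$
Define $\tilde q=I[z\mapsto q_{T(z')}]$ on $D$. Summing Lemma 2.2(c) along the paths gives
$$\|\nabla\tilde q\|_{D\cap Q_z}+\|q-\tilde q\|_{G_0\cap Q_z}\le Cr(z)^m\|g_1,H_1\|_{D\cap Q_z(Cr(z))}.\tag{5.4}$$

**Step 3. The approximate solution.** Let $\xi$ be any admissible field. Define
$$\zeta^\ell=\varphi*(\xi1_{D^\ell}),\qquad\hat\zeta^\ell=I\big[(\zeta^\ell1_{\{\delta_\ell\ge4C_1r\}})\circ T^\ell\big],\qquad U=\sum_{\ell,j}\hat\zeta^\ell_jW_j^\ell .$$

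**Lemma 5.1.** *We have $U\in H^1_0(O)$, and $\operatorname{div}U=0$ outside $G_0$. There are fields $J,\Pi,g,H$, and a skew matrix field $\sigma$ compactly supported in $\bigcup D^\ell$, such that*
$$U=K\xi+\operatorname{div}\sigma+J,\tag{5.5}$$
$$(\nabla U,\nabla\phi)=(\xi,\phi)+(\Pi,\operatorname{div}\phi)+\mathcal R(\phi)\qquad(\phi\in\mathcal H),\tag{5.6}$$
*where $\mathcal R(\phi)=(g,\phi)+(H,\nabla\phi)$. With a tame field $Y$ that does not depend on $\xi$,*
$$\|J,g,H,\operatorname{div}U\|_z+\Big\|U-\sum_\ell W^\ell\zeta^\ell,\ \nabla U-\sum_\ell(\nabla W^\ell)\zeta^\ell\Big\|_z\le Y\mathsf e,$$
$$\|\sigma,\Pi\|_z\le Y\langle\delta\rangle^{1-\beta}\mathsf a,\qquad\|\nabla U\|_z\le Y\mathsf a .$$

*Proof.* On $Q_z$ we have
$$|\zeta^\ell|\le C\mathsf a,\qquad|\nabla\zeta^\ell|+\|\zeta^\ell-\xi1_{D^\ell}\|_z\le\frac{C\mathsf a}{\langle\delta\rangle},\qquad|\hat\zeta^\ell-\zeta^\ell|+|\nabla\hat\zeta^\ell|\le\frac{Cr^m\mathsf a}{\langle\delta\rangle}.\tag{5.7}$$
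The first two are the usual mollifier bounds. If $\delta(z)\le8C_1r(z)$, the third follows from the first. If $\delta_\ell(z)>8C_1r(z)$, the indicator equals $1$ on $Q_z(r(z))$, and the third follows from the second. In the remaining case $z$ is deep in another subdomain, and both functions vanish.

Suppose $\hat\zeta^\ell\not\equiv0$ on $Q_z$. Then $\delta_\ell(z)\ge2C_1r(z)$. Any filled cluster of either medium that contains a neighbour of $z$ lies, with its own neighbours, where the two media agree. So near $Q_z$ we have $F=F^\ell$, and on $Q_z$ the sets $G^\ell$, $G(\Gamma)$ and $G_0$ coincide.

With (T2), this proves the first two assertions, since $\operatorname{div}U=\sum W_j^\ell\cdot\nabla\hat\zeta_j^\ell$. It also shows that $\hat\zeta_j^\ell\phi$ may be used in (4.2) whenever $\phi\in\mathcal H$.

Choose bounded Lipschitz functions $\theta_i^\ell$, $i\ge1$, supported in $\{2^{i-1}\le\delta_\ell\le2^{i+1}\}$, with $|\nabla\theta_i^\ell|\le C2^{-i}$ and $\sum_i\theta_i^\ell=1$ on $\{\delta_\ell\ge2\}$. Put
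$$\sigma=\sum_{\ell,j,i}\theta^\ell_i\zeta_j^\ell\,\sigma^\ell_{j,2^i},\qquad\Pi_0=\sum_{\ell,j,i}\theta_i^\ell\zeta_j^\ell\,\tau^\ell_{j,2^i}.$$
On $Q_z$ only boundedly many $i$ contribute, and for these $2^i$ is comparable to $\langle\delta(z)\rangle$. By (4.1), (4.3) and (5.7), we get $\|\sigma,\Pi_0\|_z\le Y\langle\delta\rangle^{1-\beta}\mathsf a$ and
$$\Big\|\sum\hat\zeta_j^\ell(W_j^\ell-K^\ell e_j)-\operatorname{div}\sigma\Big\|_z+\Big\|\sum\hat\zeta_j^\ell\nabla\tilde\pi_j^\ell-\nabla\Pi_0\Big\|_z\le Y\mathsf e .\tag{5.8}$$
This gives (5.5) with the stated bound on $J$.

Finally, test (4.2) with $\hat\zeta_j^\ell\phi$ and sum over $\ell$ and $j$. We obtain (5.6) with
$$\Pi=\Pi_0+\sum\pi_j'^{\ell}\hat\zeta_j^\ell,\qquad H=\sum W_j^\ell\otimes\nabla\hat\zeta_j^\ell,$$
$$g=\Big(\sum_\ell\hat\zeta^\ell-\xi\Big)+\Big(\nabla\Pi_0-\sum\hat\zeta_j^\ell\nabla\tilde\pi_j^\ell\Big)+\sum\big(\pi_j'^{\ell}\nabla\hat\zeta_j^\ell-(\nabla W_j^\ell)\nabla\hat\zeta_j^\ell\big).$$
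The remaining bounds follow from (4.1), (5.7) and (5.8). ∎

From now on, sums run over $\mathbb Z_D$. By (2.3), (1.6) and the slow variation of $\mathsf e$,
$$|\mathcal R(\phi)|\le\sum_zY\mathsf e\,\|\nabla\phi\|_z .\tag{5.9}$$
Let $q$ satisfy (5.3). Since $\operatorname{div}\sigma$ is divergence-free and compactly supported in $D$, (5.5) gives
$$(q,\operatorname{div}U)=(q-\tilde q,\operatorname{div}U)-(\nabla\tilde q,K\xi+J).$$
By (5.4) and the same rearrangement of the sum,
$$|(q,\operatorname{div}U)+(K\xi,\nabla\tilde q)|\le\sum_zY\mathsf e\,\|g_1,H_1\|_z .\tag{5.10}$$
If $\xi$ is a Darcy field, then $(K\xi,\nabla\tilde q)=0$ by (1.2).

**Step 4. The energy estimate.** Let $\xi=f-\nabla P$, $w=u-U\in\mathcal H$ and $q=p-P-\Pi$. Subtracting (5.6) from the equation for $u$ gives
$$(q,\operatorname{div}\phi)=(\nabla w,\nabla\phi)+\mathcal R(\phi)\qquad(\phi\in\mathcal H).\tag{5.11}$$
Take $\phi=w$, and use $\operatorname{div}w=-\operatorname{div}U$ together with (5.9) and (5.10):
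$$\|\nabla w\|^2\le\sum_zY\mathsf e\,\big(\|\nabla w\|_z+Y\mathsf e\big).$$
Since $\mathsf e$ is deterministic, Minkowski's inequality and (5.2) give
$$\|\nabla w\|\le\|Y\mathsf e\|_{\ell^2}\preceq\varepsilon^s.\tag{5.12}$$
With Lemma 5.1, this is the gradient estimate. For $a<2$, (2.4) and Hölder's inequality give $\|w\|_{L^a(D)}\preceq|D|^{1/a-1/2}\varepsilon^s$, which rescales to the velocity estimate.

For $a=2$, let $t$ be the least integer such that, in the standard tiling by cubes of side $t$, every tile meeting $D$ has at least half of its sites good. By (2.1), $\mathbb P(t>k)\le C\varepsilon^{-d}e^{-k^d}$. Hence $t\preceq|\log\varepsilon|^{1/d}$.

By (G1), $w$ vanishes on a fixed fraction of each tile enlarged by $1$. Thus $\|w\|\le Ct\|\nabla w\|$. If cubes of a fixed size contain a fixed volume of solid, then $\|w\|\le C\|\nabla w\|$ directly. This proves part (a).

**Step 5. The weak estimate.** The fields $Y$ above do not depend on the data, and $\max_{\mathbb Z_D}Y\preceq\varepsilon^{-\nu}$ for every $\nu>0$. Write $A\lessapprox B$ if $A\le(\max_{\mathbb Z_D}Y)B$ for such a field. The following bounds hold for all data simultaneously, so the data may be random.

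Let $\|f'\|_*\le C$, and let $u',p',w'$ be the corresponding solution and error. Testing the equation for $u'$ with $w$, and (5.11) with $u'$, gives
$$(f',w)=-\mathcal R(u')+(p',\operatorname{div}U).$$
Apply (5.9), and (5.10) with the pressure $p'$. Let $\mathsf a'$ be the sum of the majorants of $f'$ and of its Darcy field. By (5.2) and the first inequality of (5.12),
$$|(f',w)|\lessapprox\sum_z\mathsf e\,\|\nabla u',f'\|_z\lessapprox\sum_z\mathsf e\,\big(\mathsf a'+\|\nabla w'\|_z\big)\lessapprox\varepsilon^{\gamma_0}.\tag{5.13}$$
By (5.5) and $\delta\le C/\varepsilon$,
$$|(f',U-K\xi)|\le|(f',J)|+\|\nabla f'\|\,\|\sigma\|\lessapprox\varepsilon^{\gamma_0}+\varepsilon^\beta .$$
Taking the supremum over $f'$ bounds the first term of (1.5) by $\varepsilon^{\gamma_0}$, in the sense of $\lessapprox$.

**Step 6. The pressure.** Let $q$ be as in (5.11), and fix the constant in $p$ so that $\int_D\tilde q=0$. We may assume $\tilde q\ne0$. By [8] and scaling, there is $\psi\in H^1_0(D)$ with
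$$\operatorname{div}\psi=\varepsilon\tilde q/\|\tilde q\|_D,\qquad\|\psi\|_*\le C.$$
Apply Lemma 5.1 to $\xi''=K^{-1}\psi$, and mark the resulting objects with two primes. By (5.10) and (5.12),
$$\varepsilon\|\tilde q\|_D=-(K\xi'',\nabla\tilde q)\lessapprox|(q,\operatorname{div}U'')|+\varepsilon^{2s}.$$

Use (5.11) with $\phi=U''$, and then (5.6) for $U''$ with $\phi=w$:
$$(q,\operatorname{div}U'')=(\xi'',w)-(\Pi'',\operatorname{div}U)+\mathcal R''(w)+\mathcal R(U'').$$
The first term is $\lessapprox\varepsilon^{\gamma_0}$ by (5.13). The second is $\lessapprox\varepsilon^{\beta-1}\sum\mathsf a''\mathsf e\lessapprox\varepsilon^{\gamma_0+\beta-1}$. By (5.9), the last two are $\lessapprox\varepsilon^{2s}$ and $\lessapprox\varepsilon^{\gamma_0}$.

Moreover $\|q-\tilde q\|_{G_0}\lessapprox\varepsilon^s$ by (5.4), and $\varepsilon\|\Pi\|\lessapprox\varepsilon^\beta$. Therefore
$$\varepsilon\|p-P\|_{G_0}\lessapprox\varepsilon^{\gamma_0+\beta-1}.$$
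The left side is the rescaled pressure error in (1.5). As $\beta\uparrow1$, both $\gamma_0$ and $\gamma_0+\beta-1$ tend to $2s$. This proves Theorem 3. ∎

## 6. Sharpness and examples

**Proposition 6.1.** *Consider model (E2) or (E3). Suppose that $\|\xi\|_{L^2(\{\operatorname{dist}(\cdot,\partial\Omega)<t\})}\ge c\sqrt t$ for small $t$. This holds, for example, if $\xi$ is continuous on $\overline\Omega$ and not identically zero on $\partial\Omega$. Then, for small $\varepsilon$,*
$$\mathbb E\|\varepsilon\nabla u_\varepsilon-(\nabla W)(\tfrac\cdot\varepsilon)\xi_\varepsilon\|_{L^2(\Omega)}\ge c'\sqrt\varepsilon .$$

*Proof.* These models are invariant under all translations. By uniqueness in (1.3), $\mathbb EW=K$ is constant, so $\mathbb E\nabla W=0$.

Use the scaling of Section 5.2, and put $\bar u=\mathbb Eu\in H^1_0(D)$. Then $\|\nabla\bar u\|$ is at most the expected gradient error. Pointwise,
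$$|\mathbb Ew|^2\le\mathbb E[r^{2m}]\,\mathbb E[r^{-2m}|w|^2].$$
So (2.4), (5.7), (5.12) and Lemma 5.1 give $\|\bar u-K\xi\|_D\le C\sqrt\varepsilon$.

Fix $t$ large. By hypothesis and Hardy's inequality, for small $\varepsilon$,
$$\sqrt\varepsilon\le c\sqrt{t\varepsilon}-C\sqrt\varepsilon\le\|\bar u\|_{\{\delta<t\}}\le Ct\|\nabla\bar u\|.\qquad∎$$

**Verification of the examples.** Condition (H1) is clear. For the Poisson models, take $\omega_z$ to be the process in $z+[0,1)^d$, translated to the origin. For (E4), conditions (H2) and (H3) follow from compactness of the period cell and connectedness.

In (E1) and (E2), $\mathcal F$ is a locally finite union of open boxes or balls, so (H2) holds. Throughout the supercritical phase, with probability tending to one, a box of side $n$ contains exactly one cluster of diameter at least $cn$, for any fixed small $c>0$; see Penrose and Pisztora [21]. Together with the existence of an infinite cluster, this gives (H3).

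In (E3), the normals of the spheres through any common point are almost surely linearly independent. So $\mathcal F$ is locally Lipschitz, and (H2) holds. For $\lambda<\lambda_c$ the diameters of the solid clusters have exponential tails [12]. With probability tending to one, all clusters meeting $Q(5L)$ therefore have diameter at most $\sqrt L$.

On this event, consider the following disjoint closed sets: the complement of $Q(4L)$ together with the clusters meeting it, and each of the finitely many remaining clusters. None of them separates two points of $\mathcal F_L\cap Q(2L)$. By the Phragmén–Brouwer property of $\mathbb R^d$, neither does their union. This is the second requirement of (H3).

For the first requirement, exponential tails also show that the convex hulls of the solid clusters form a locally finite family. Choose a cluster that is not enclosed by another, and a fluid point just outside its outer boundary. No cluster separates this point from infinity, so by the same property it lies in $\mathcal F_\infty$. Hence $\mathcal F_L$ meets $Q(L)$ with probability tending to one.
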